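\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}
\DeclareMathOperator{\cl}{cl}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Generic Rigidity Matroids in Three Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Whiteley's conjecture that the generic rigidity matroid of $3$-dimensional bar-joint frameworks equals the generic $C_2^1$-cofactor matroid. Together with the work of Clinch, Jackson and Tanigawa, this gives a combinatorial characterization of generic rigidity in $\R^3$ and settles the conjectures of Dress and Graver. As a consequence, Tanigawa's characterization of body-rod-bar frameworks in $\R^3$ extends to bodies of all dimensions, including single joints.
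\end{abstract}

\section{Introduction}

Laman's theorem~\cite{Laman} describes the generically rigid bar-joint frameworks in the plane by a counting condition. In $\R^3$ the analogous count is not sufficient, and characterizations have been confined to special graph classes and special structural models. Tay treated rigid bodies linked by bars~\cite{Tay84} and rods linked by bars~\cite{Tay89}. Tanigawa~\cite{Tan} allowed bodies and rods together. In $\R^3$ his theorem says that a set of generic bars is independent if and only if each of its nonempty subsets $F$ satisfies
\begin{equation}\label{eq:tan}
|F|\le 6|B(F)|+5|R(F)|-6,
\end{equation}
where $B(F)$ and $R(F)$ are the sets of bodies and rods met by $F$. He presented the passage from bodies to rods as a step towards the remaining case of $0$-dimensional bodies, which is the bar-joint problem itself.

Three conjectures predict the answer to that problem. Graver~\cite{Graver} conjectured that the generic $3$-dimensional rigidity matroid ${\cal R}_3$ is the unique maximal abstract $3$-rigidity matroid. Dress proposed a formula for the rank of a closed graph in terms of its maximal cliques (see~\cite{GSS}). Whiteley~\cite[Conjecture 10.3.2]{W96} conjectured that ${\cal R}_3$ equals the generic $C_2^1$-cofactor matroid ${\cal C}$ of spline theory. Clinch, Jackson and Tanigawa~\cite{CJT1,CJT2} proved the statements of Graver and Dress with ${\cal C}$ in place of ${\cal R}_3$. Recently Jackson, Jord\'an and Vill\'anyi~\cite{JJV} showed that Dress's formula is an upper bound for the rank in ${\cal R}_3$, and that the conjectures of Dress and Whiteley are equivalent. A rigidity criterion of a different kind, based on straightening tableaux, was given by Heaton~\cite{Heaton}.

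Our main result is Whiteley's conjecture.

\begin{theorem}\label{thm:main}
${\cal R}_3(K_n)={\cal C}(K_n)$ for every $n$.
\end{theorem}

The conjectures of Dress and Graver follow, as does a min-max formula for the rank (Corollary~\ref{cor:rank}). We deduce a characterization for frameworks of bodies, panels, rods and joints linked by bars (Theorem~\ref{thm:mixed}), which reduces to (\ref{eq:tan}) for bodies and rods.

The obstacle to an inductive proof is a vertex of degree five. As essentially shown by Cruickshank~\cite{Cr}, such a vertex can behave exceptionally in two ways. Either its neighbors move affinely, or they form a bar and a triangle that move as if pinned together at a point of the bar's line which is not a joint. We add a statement about each situation to the induction hypothesis. The idea of following an exceptional motion through the deletion of other vertices comes from~\cite{CJT1}. The affine situation is the harder one, because it does occur, in $K_{5,4}$~\cite{BR,W84}. We show that $K_{5,4}$ is its only source. In a smallest counterexample the vertices of degree five can be moved from one neighborhood to another. We collect them into copies of $K_{5,4}$ and then obtain a contradiction by counting degrees.

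Section~\ref{sec:pre} fixes the model and states the results that we quote. Section~\ref{sec:five} studies motions of five points. Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}, and Section~\ref{sec:mixed} derives the consequences.

Until Section~\ref{sec:mixed} all graphs are simple, and adding a loop or an existing edge changes nothing. We write $N(v)$ for the neighborhood of $v$ and $K(S)$ for the edge set of the complete graph on $S$. A set with $j$ elements is a \emph{$j$-set}.

\section{Preliminaries}\label{sec:pre}

\subsection{Motions and strain forms}

We use homogeneous coordinates. A \emph{configuration} is a map $p:V\to\R^4$. It is always assumed \emph{generic}, that is, its coordinates are algebraically independent over $\Q$. A \emph{velocity field}, or simply a \emph{field}, is a map $y:V\to\R^4$ with $y_v\cdot p_v=0$ for all $v$. For $\mu\in\R^V$ put $p(\mu)=\sum\mu_vp_v$ and $y(\mu)=\sum\mu_vy_v$. The \emph{strain form} of $y$ is
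\[
\eps_y(\mu,\nu)=y(\mu)\cdot p(\nu)+y(\nu)\cdot p(\mu).
\]
We identify vertices with unit vectors of $\R^V$, so that $\eps_y(v,v)=0$. If $p_v=t_v(\bar p_v,1)$ and $y_v=t_v(\bar y_v,-\bar y_v\cdot\bar p_v)$, then $\eps_y(u,v)=-t_ut_v(\bar p_u-\bar p_v)\cdot(\bar y_u-\bar y_v)$. Hence the functionals $y\mapsto\eps_y(u,v)$ represent ${\cal R}_3$. We denote its rank function by $r$. Independence refers to ${\cal R}_3$ unless stated otherwise.

A \emph{motion} of a graph $H$ is a field with $\eps_y(u,v)=0$ for every edge $uv$. The motions form a space $M(H)$ of dimension $3|V|-r(H)$. Vertices $u,v$ are \emph{linked} in $H$ if $\eps_y(u,v)=0$ for all $y\in M(H)$. In particular each vertex is linked to itself. A vertex is \emph{linked to a set} if it is linked to every member. The linked pairs of distinct vertices form the closure $\cl(H)$.

For a space $L$ of fields and $S\subseteq V$, let $L[S]$ be the space of restrictions to $\R^S$ of the forms $\eps_y$, $y\in L$. Then
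\begin{equation}\label{eq:dof}
\dim M(H)[S]=r(H+K(S))-r(H).
\end{equation}
We call $S$ \emph{rigid in $H$} if $M(H)[S]=0$. We use the following standard facts freely (see~\cite{GSS,W96}).
\begin{itemize}
\item The form $\eps_y$ vanishes on $\R^S$ if and only if $y$ agrees on $S$ with a \emph{trivial} field $v\mapsto mp_v$, where $m$ is skew-symmetric.
\item An independent graph on $n\ge3$ vertices has at most $3n-6$ edges, with equality only if it is rigid. Every $K_5$ is a circuit.
\item Up to three edges at a vertex $v$ are independent over any set of edges avoiding $v$.
\item Two maximal cliques of a closed graph share at most two vertices.
\end{itemize}

Our spaces of fields are given by linear equations over $\Q(p)$. Statements about their dimensions and inclusions therefore hold at every generic configuration once they hold at one. We often fix all points except one point $p_w$ and move the latter to a position $\xi$. Such a $\xi$ is called \emph{generic} if the new configuration is generic. The generic $\xi$ are dense in $\R^4$.

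\subsection{The cofactor matroid}

Let $r_{\cal C}$ be the rank function of ${\cal C}$. It depends only on the graph, every $K_5$ is a circuit, and $r_{\cal C}(K_n)=3n-6$ for $n\ge3$~\cite{W96}. Beyond this we need only the next theorem. A sequence $C_1,\dots,C_t$ $(t\ge0)$ of edge sets of copies of $K_5$ is \emph{proper} if no $C_i$ is contained in the union of its predecessors.

\begin{theorem}[Clinch, Jackson and Tanigawa]\label{thm:CJT}\
\begin{itemize}
\item[(a)] Every graph $H$ satisfies $r(H)\le r_{\cal C}(H)$ \cite{CJT1}.
\item[(b)] If $F$ is closed in ${\cal C}$, then $|E(F)|-r_{\cal C}(F)=\sum_X\binom{|X|-3}{2}$, where $X$ ranges over the maximal cliques of size at least five \cite[Theorem 6.3]{CJT2}.
\item[(c)] For $E\subseteq E(K_n)$, $r_{\cal C}(E)$ is the minimum of $|E\cup C_1\cup\dots\cup C_t|-t$ over all proper sequences in $K_n$ \cite{CJT2}.
\end{itemize}
\end{theorem}

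Part (b) is Dress's formula subtracted from the number of edges, using $\binom j2-(3j-6)=\binom{j-3}2$. Part (c) is used only in Section~\ref{sec:mixed}.

\subsection{Stresses of closed graphs}

A \emph{stress} of $F$ is a symmetric $V\times V$ matrix that vanishes on nonadjacent pairs of distinct vertices and all of whose rows $\delta$ satisfy $p(\delta)=0$. Taking off-diagonal entries identifies the stresses with the linear dependencies among the edge functionals. So they form a space of dimension $s(F)=|E(F)|-r(F)$.

For a $5$-set $A$, let $\lambda_A\in\R^A$ be the nonzero vector, unique up to scale, with $p(\lambda_A)=0$. All five entries are nonzero. The stress of $K(A)$ is $\lambda_A\lambda_A^\top$. The next proof uses the reduction to cones from~\cite[Section 3]{JJV}.

\begin{lemma}\label{lem:stress}
Suppose that $r=r_{\cal C}$ for graphs with at most $n$ vertices. Then every stress of a closed graph $F$ with at most $n$ vertices is a linear combination of the matrices $\lambda_X\lambda_X^\top$, where $X$ ranges over the $5$-cliques of $F$.
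\end{lemma}
\begin{proof}
For a complete graph on at least three vertices, the edges meeting a fixed triangle form a base, and all its fundamental circuits are copies of $K_5$. So the lemma holds for complete graphs.

In general we use induction on the number of vertices. Choose a vertex $v$, and let $F_1$ be the subgraph induced by $N(v)+v$. Induced subgraphs of $F$ are closed, so Theorem~\ref{thm:CJT}(b) gives
\[
s(F)-s(F-v)=\sum_{X\ni v}(|X|-4)=s(F_1)-s(F_1-v),
\]
where $X$ ranges over maximal cliques of size at least five. The two sides are the dimensions of the spaces of $v$-th rows of stresses of $F$ and of $F_1$. Hence every stress of $F$ is a stress of $F_1$ plus a stress of $F-v$.

It remains to treat $F_1$, which is the cone over $F_1-v$. A graph is independent (rigid) in the plane if and only if its cone is independent (rigid) in $\R^3$~\cite{W83}. So the cone over a $2$-dimensional base of $F_1-v$ is a base of $F_1$, and each of its fundamental circuits lies in the cone over a $2$-dimensional circuit. Circuits in the plane are rigid by Laman's theorem. Thus each of these fundamental circuits lies in a clique of $F$.
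\end{proof}

\section{Motions of Five Points}\label{sec:five}

\subsection{Affine motions}

Fix a $4$-set $T$. For a field $y$, let $m_y$ be the matrix with $y_t=m_yp_t$ for $t\in T$, and put
\[
Q_y(\xi)=\xi\cdot m_y\xi,\qquad \phi_z(y)=y_z+m_y^\top p_z\quad(z\in V).
\]
For $t\in T$ and $\nu\in\R^T$ we have
\begin{equation}\label{eq:Q}
Q_y(p_t)=0,\qquad \eps_y(\nu,\nu)=2Q_y(p(\nu)),\qquad \eps_y(z,t)=\phi_z(y)\cdot p_t .
\end{equation}
Also $Q_y(p_z)=\phi_z(y)\cdot p_z$.

A field $y$ is \emph{affine} on a $5$-set $A$ if $y(\lambda_A)=0$, or equivalently if $\eps_y(\lambda_A,\cdot)$ vanishes on $\R^A$. For $T\subset A$, this says that $y_x=m_yp_x$ for all $x\in A$, and then (\ref{eq:Q}) holds with $A$ in place of $T$. The set $A$ is \emph{affine in $H$} if every motion of $H$ is affine on $A$. The larger side of $K_{5,4}$ is a nonrigid example; its motion comes from the quadric through the nine points.

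\begin{lemma}\label{lem:quadric}
Let $A$ be a $5$-set and $B$ a set with $3\le|B|\le5$. Let $L$ be a space of fields that are affine on $A$ and satisfy $\eps_y(x,z)=0$ for all $x\in A$ and $z\in B$. Then each $Q_y$ vanishes at the points of $A\cup B$, and $\dim L[A]\le5-|B|$. If $A\cap B\ne\emptyset$, then $L[A]=0$.
\end{lemma}
\begin{proof}
By (\ref{eq:Q}), $L[A]$ is isomorphic to $\{Q_y:y\in L\}$, and $\phi_z(y)=0$ for $z\in B$. So $Q_y(p_z)=0$. Generic points impose independent conditions on the $10$-dimensional space of quadratic forms, which settles the case $A\cap B=\emptyset$.

If $z\in A\cap B$, then $(m_y+m_y^\top)p_z=0$, so $Q_y$ descends to $\R^4/\R p_z$. If there is exactly one such $z$, we obtain a conic through at least six generic points. If there are two, we obtain a binary quadratic form with three zeros. In both cases $Q_y=0$.
\end{proof}

\subsection{Pins}

Fix a labelled $5$-set $N=\{a,b,c_1,c_2,c_3\}$ and write $\lambda=\lambda_N$. Let $\alpha,\beta$ be nonzero reals with $\alpha\lambda_a+\beta\lambda_b\ne0$. Consider the fields on $N$ given by
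\begin{equation}\label{eq:pin}
y_a=\alpha v,\qquad y_b=\beta v,\qquad y_{c_1}=y_{c_2}=y_{c_3}=0\qquad(v\perp p_a,p_b).
\end{equation}
They fix the triangle and turn the bar $ab$ about the point $\beta p_a-\alpha p_b$. Their strain forms make up a $2$-dimensional space $\Pi=\Pi(\alpha:\beta)$, which we call a \emph{pin space}.

As quadratic forms in $\nu\in\R^N$, the members of $\Pi$ are the products $(\alpha\nu_a+\beta\nu_b)g(\nu)$, where $g$ is a linear form in $\nu_{c_1},\nu_{c_2},\nu_{c_3}$ with $g(\lambda)=0$. Every strain form has $\eps(\lambda,\lambda)=0$. Hence a strain form lies in $\Pi$ if and only if it vanishes on the pairs $ab$ and $c_ic_j$ and satisfies
\begin{equation}\label{eq:pineq}
\beta\eps(a,c_i)-\alpha\eps(b,c_i)=0\qquad(i=1,2,3).
\end{equation}
Pin spaces with different ratios $\alpha:\beta$ meet only in $0$. We say that $H$ has a \emph{hidden pin} if $0\ne M(H)[N]\subseteq\Pi$ for some labelled $5$-set $N$ and some pin space $\Pi$.

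\begin{lemma}\label{lem:close}
Suppose that $ab$ and the pairs $c_ic_j$ are linked in $H$, and that $L[N]=\Pi$ for a hyperplane $L$ of $M(H)$. Then some graph on $V(H)$ has a hidden pin.
\end{lemma}
\begin{proof}
If (\ref{eq:pineq}) holds on $M(H)$, take $H$ itself. Otherwise one of the equations (\ref{eq:pineq}), say the $i$-th, defines $L$ in $M(H)$. The motions of $H+ac_i+bc_i$ then form a subspace of codimension at most one in $L$, so this graph has a hidden pin.
\end{proof}

\begin{lemma}\label{lem:two}
Let $L$ be either $M(H)$ or the space of motions of $H$ that are affine on a given $5$-set $A$. If $L[N]$ is spanned by its intersections with the spaces $\Pi(\alpha:\beta)$, then at most two of these intersections are nonzero.
\end{lemma}
\begin{proof}
Let $\Phi$ be the rational map on $(\R^4)^V$ that records the vectors $p_{c_i}$, the products $p_u\cdot p_v$ for $u=v$ and for $uv\in E(H)$, and, in the second case, the ratios of the entries of $\lambda_A$. The kernel of $d\Phi$ at $p$ consists of the fields in $L$ that vanish at $c_1,c_2,c_3$. The space $L$ contains the trivial fields. So, by assumption, each member of this kernel restricts on $N$ to a sum of fields of the form (\ref{eq:pin}).

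It follows that the $1$-form $\theta=p_b\cdot dp_a$ vanishes on $\ker d\Phi$ at $p$. Since $p$ is generic, $\Phi$ has constant rank near $p$ and $\theta$ vanishes on $\ker d\Phi$ there. Thus $\theta$, and hence $d\theta$, restricts to zero on the fiber through $p$. For two members $y,y'$ of the kernel of the form (\ref{eq:pin}) we get
\[
0=d\theta(y,y')=y_b\cdot y'_a-y'_b\cdot y_a=(\beta\alpha'-\beta'\alpha)\,v\cdot v'.
\]
Three different ratios would give three pairwise orthogonal nonzero vectors in the plane $\{p_a,p_b\}^\perp$.
\end{proof}

\subsection{Attaching a vertex}

Join a new vertex $w$ at a generic position $\xi$ to a set $N$ with $|N|\le5$. A field $y$ extends across the new edges if and only if the equations $y_w\cdot\xi=0$ and $y_w\cdot p_v=-y_v\cdot\xi$ $(v\in N)$ are solvable. This is always the case if $|N|\le3$. Otherwise choose $\nu\in\R^N$ with $p(\nu)=\xi$. The conditions for solvability are
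\begin{equation}\label{eq:ext}
\eps_y(\nu,\nu)=0\quad\text{if }|N|=4,\qquad
\eps_y(\nu,\nu)=\eps_y(\lambda_N,\nu)=0\quad\text{if }|N|=5 .
\end{equation}
Note that $\eps_y(\lambda_N,\nu)=y(\lambda_N)\cdot\xi$. The new edges are independent over a graph $H$ exactly when these $|N|-3$ conditions are independent on $M(H)$.

\begin{lemma}\label{lem:forms}
Let $P$ be a linear space of pairs $(q,g)$ of forms, where $g$ is linear and $q$ has a fixed degree $j\in\{1,2\}$. Suppose that for every $\xi$ the functionals $q(\xi)$ and $g(\xi)$ on $P$ are dependent. Then $\dim P\le1$, or $g=0$ throughout $P$, or $q=hg$ throughout $P$ for a fixed, possibly zero, form $h$ of degree $j-1$.
\end{lemma}
\begin{proof}
Any two members satisfy $qg'=q'g$. Fix a member with $g\ne0$, if there is one. Then $q'=(q/g)g'$ for every member. If every $g'$ is a multiple of $g$, then $\dim P=1$. Otherwise $g$ divides $q$.
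\end{proof}

The following is a version of Cruickshank's result~\cite{Cr}.

\begin{lemma}\label{lem:class}
Let $N$ be a $5$-set, and let $L$ be a space of fields on which the two conditions (\ref{eq:ext}) are dependent for all generic $\xi$. If $\dim L[N]\ge2$, then one of the following holds:
\begin{itemize}
\item[(a)] every field of $L$ is affine on $N$;
\item[(b)] $L[N-a]=0$ for some $a\in N$;
\item[(c)] $L[N]$ is a pin space for some labelling of $N$.
\end{itemize}
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:forms} to the forms $q(\nu)=\eps_y(\nu,\nu)$ and $g(\nu)=\eps_y(\lambda_N,\nu)$ on $\R^N$. If (a) fails, then $q=hg$ for a fixed linear form $h$. We have $g(\lambda_N)=0$, and polarization gives $h(\lambda_N)=2$. Since $q$ vanishes at the unit vectors, $h$ and $g$ have disjoint supports. The forms $g$ span a space of dimension at least two and vanish at $\lambda_N$, so their supports cover at least three vertices. Hence the support of $h$ has one element, which gives (b), or two, which gives (c).
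\end{proof}

\section{Bar-joint Frameworks}\label{sec:main}

We prove Theorem~\ref{thm:main} in the following stronger form.

\begin{theorem}\label{thm:strong}
Every graph $H$ has the following properties.
\begin{itemize}
\item[(R)] $r(H)=r_{\cal C}(H)$.
\item[(P)] $H$ has no hidden pin.
\item[(A)] If a $5$-set $A$ is affine in $H$, then at least four vertices are linked to $A$ in $H$.
\end{itemize}
\end{theorem}

The conclusion of (A) holds trivially if $A$ is rigid. The proof is by induction on the number $n$ of vertices, and there is nothing to prove for $n\le4$. Throughout this section $n\ge5$, and all three properties are assumed for graphs with fewer than $n$ vertices.

\subsection{Proof of (R)}

By Theorem~\ref{thm:CJT}(a), it suffices to show that a ${\cal C}$-independent graph $H$ on $n$ vertices is independent. Choose a vertex $w$ of degree at most five, and put $N=N(w)$ and $M=M(H-w)$. The graph $H-w$ is independent by induction.

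Let $S\subseteq N$ with $|S|\ge4$. In ${\cal C}$, the edges from $w$ to $S$ have rank $|S|$ over $H-w$. They have rank at most three over $H-w+K(S)$, because every $K_5$ is a circuit. By induction and (\ref{eq:dof}), $\dim M[S]\ge|S|-3$.

If $|N|\le4$, it follows that the edges at $w$ are independent over $H-w$. If $|N|=5$ and they are not, then Lemma~\ref{lem:class} applies to $M$. In case (a), property (A) and Lemma~\ref{lem:quadric} give $\dim M[N]\le1$, which is false. Case (b) contradicts $\dim M[N-a]\ge1$, and case (c) contradicts (P). \qed

\medskip
From now on Lemma~\ref{lem:stress} is available for graphs with at most $n$ vertices.

\subsection{Singular vertices}

Let $H$ have $n$ vertices, and let $w$ have degree at most five. For generic $\xi$, let $M_\xi$ be the space of motions of $H-w$ that extend to $H$ when $p_w=\xi$. The \emph{envelope} of $w$ is the sum $L$ of these spaces over all generic $\xi$. It is defined over $\Q(p|_{V-w})$: it is spanned by the coefficient vectors of a basis of $M_\xi$ that is polynomial in $\xi$.

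A linear functional on the fields of $V-w$ that is defined over $\Q(p|_{V-w})$ vanishes on $M(H)$ if and only if it vanishes on $L$. This applies to $\eps_y(u,v)$ for $u,v\ne w$, and to the coordinates of $y(\lambda_A)$ for $w\notin A$.

We call $w$ \emph{regular} if $L=M(H')$ for some graph $H'$ on $V-w$, and \emph{singular} otherwise.

\begin{lemma}\label{lem:sing}
Let $w$ be singular, with envelope $L$ and neighborhood $N$.
\begin{itemize}
\item[(i)] $|N|=5$, and $L$ is a hyperplane of $M(H-w)$. It consists of the motions of $H-w$ that are affine on $N$, and $\dim L[N]\ge2$.
\item[(ii)] Two vertices of $H-w$ that are linked in $H$ are linked in $H-w$.
\item[(iii)] $w$ is linked in $H$ to no vertex outside $N+w$.
\end{itemize}
\end{lemma}
\begin{proof}
Put $M=M(H-w)$. Then $L\ne M$, so $|N|\ge4$. If $M_\xi=L$ for generic $\xi$, then (\ref{eq:ext}) gives $L=M(H-w+K(N))$, which is impossible. So $M_\xi\subsetneq L\subsetneq M$. Hence $|N|=5$, $L$ is a hyperplane, and the conditions (\ref{eq:ext}) have rank two on $M$ and rank one on $L$. Moreover $\dim L[N]\ge2$, since otherwise $M_\xi$ would not depend on $\xi$.

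If $\eps_y(u,v)$ vanished on $L$ but not on $M$, we would have $L=M(H-w+uv)$. This proves (ii).

Apply Lemma~\ref{lem:class} to $L$. In case (b), part (ii) gives $M[N-a]=0$. Choosing $\nu\in\R^{N-a}$, we see that (\ref{eq:ext}) has rank at most one on $M$, a contradiction. In case (c), part (ii) and Lemma~\ref{lem:close} give a hidden pin on $n-1$ vertices. So $L$ is affine on $N$. The space $M$ is not, since (\ref{eq:ext}) has rank two on it. This proves (i).

Suppose that (iii) fails. Then an edge at $w$ lies in a circuit of $\cl(H)$. By Lemma~\ref{lem:stress}, $w$ lies in a clique $\{w,c_1,c_2,c_3,c_4\}$ of $\cl(H)$. By (ii), $\{c_1,\dots,c_4\}$ is rigid in $H-w$, so any three of the edges $wc_i$ span the fourth over $H-w$. Extend $wc_1,wc_2,wc_3$ by edges $wa,wb$ to a base of $\cl(H)$ over $H-w$. Replacing $N$ by $\{a,b,c_1,c_2,c_3\}$ or by $\{a,b,c_1,c_2,c_4\}$ changes neither $\cl(H)$ nor $L$. By (i), each $y\in L$ is affine on both sets, so it is given by a single matrix on all six points. This matrix is skew-symmetric, because $\{c_1,\dots,c_4\}$ is rigid. That contradicts the dimension bound in (i).
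\end{proof}

The next lemma deforms the configuration inside the kernel of the stresses, a device from the theory of global rigidity~\cite{Con,GHT}.

\begin{lemma}\label{lem:tight}
Let $w$ be singular with envelope $L$, and put $M=M(H-w)$. Let $N\subseteq V-w$ be a $5$-set with $\dim M[N]=2$ and $\dim L[N]=1$. Then neither of the following holds:
\begin{itemize}
\item[(a)] $L$ consists of the members of $M$ that are affine on $N$;
\item[(b)] $L[N]$ lies in a pin space that does not contain $M[N]$.
\end{itemize}
\end{lemma}
\begin{proof}
Put $A=N(w)$ and $F=\cl(H-w+K(N))$. The assumptions on dimensions show that $M(F)$ is a hyperplane of $L$. So $A$ is affine in $F$, and it is not rigid in $F$ because $\dim L[A]\ge2$. By (A) there is a $4$-set $B$ of vertices linked to $A$ in $F$. Define
\[
{\cal K}=\{f\in\R^{V-w}:\lambda_X\cdot f=0\text{ for every $5$-clique $X$ of }F\}.
\]
This space contains the four coordinate functions of $p$ and those of each motion of $F$. By Lemma~\ref{lem:stress} it lies in the kernel of every stress of $F$.

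\smallskip\noindent\emph{There is $f\in{\cal K}$ with $\lambda_A\cdot f\ne0$.}
Otherwise, after scaling, $\lambda_A=\sum_X\lambda_X$ for some $5$-cliques $X$ whose vectors $\lambda_X$ are linearly independent. Let $z\in B$. Choose $\mu_X\in\R^X$ with $p(\mu_X)=p_z$, and put $\rho_X=z-\mu_X$. The matrix
\[
\sum_X(\lambda_X\rho_X^\top+\rho_X\lambda_X^\top)
=\lambda_Az^\top+z\lambda_A^\top-\sum_X(\lambda_X\mu_X^\top+\mu_X\lambda_X^\top)
\]
is a stress of $F$. Applying it to $f\in{\cal K}$ gives $\sum_X(\rho_X\cdot f)\lambda_X=0$, so $\rho_X\cdot f=0$ for each $X$. Thus $y_z=y(\mu_X)$ for every motion $y$ of $F$. Subtract a trivial field so that $y$ vanishes on one fixed $X$. Then $y$ vanishes on $B$, and hence on $A$. So $A$ is rigid in $F$, a contradiction.

\smallskip\noindent\emph{The deformation.}
Fix such an $f$. As $N$ is a $5$-clique of $F$, we may subtract a combination of the coordinate functions of $p$ and assume $f|_N=0$. For $\eta\in\R^4$ with coordinates algebraically independent over $\Q(p,f)$, put
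\[
p^\eta_v=p_v+f_v\eta\qquad(v\in V-w).
\]
This configuration is generic, since it specializes to $p$. It agrees with $p$ on $N$, and $p^\eta(\lambda_X)=0$ for every $5$-clique $X$ of $F$. By Lemma~\ref{lem:stress}, $F$ has the same stresses at $p^\eta$ as at $p$.

The vectors $(\eps_y(u,v))_{uv\in E(F)}$ of all fields $y$ form the orthogonal complement of the stress space. Hence the space $\Sigma$ of those vectors that vanish on $E(H-w)$ is the same at $p^\eta$ as at $p$. Restriction to $N$ identifies $\Sigma$ with the $2$-dimensional space $M[N]$.

Assume (a) or (b), and let $L^\eta$ be the envelope at $p^\eta$. Its image in $\Sigma$ is a line, and there are at most two possibilities for this line as $\eta$ varies. In case (a) it is the unique line of affine forms in $M[N]$. In case (b) it lies in a pin space with the given labelling. No such pin space contains $M[N]$, so Lemma~\ref{lem:two} shows that $M[N]$ has at most two lines of this kind.

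Consequently, for a Zariski dense set of $\eta$, the line is spanned by one fixed vector $\sigma\in\Sigma$. Put $\sigma_{zz}=0$. Since $L^\eta$ is affine on $A$, these $\eta$ satisfy
\[
\sum_{x\in A}\lambda^\eta_x\sigma_{xz}=0\qquad(z\in B),
\]
where $\lambda^\eta$ is the dependency of $A$ at $p^\eta$. The map $\nu\mapsto(p(\nu),f\cdot\nu)$ is an isomorphism $\R^A\to\R^5$, and $\lambda^\eta$ is the preimage of $(-\eta,1)$. So these vectors $\lambda^\eta$ span $\R^A$. Therefore $\sigma_{xz}=0$ for all $x\in A$ and $z\in B$. Lemma~\ref{lem:quadric} now gives $\dim L^\eta[A]\le1$, contrary to Lemma~\ref{lem:sing}(i).
\end{proof}

\subsection{Proof of (P)}

Suppose that $H$ has $n$ vertices and a hidden pin on $N=\{a,b,c_1,c_2,c_3\}$. Passing to a base of $\cl(H)$, we may assume that $H$ is independent and contains the four edges $ab$ and $c_ic_j$. It has at most $3n-7$ edges. A nonzero member of a pin space is nonzero on at least four pairs. So $n=5$ would give $|E(H)|\le6$ and $\dim M(H)[N]\ge3$. Hence $t=n-5\ge1$.

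Some vertex $w\notin N$ has degree at most five. This is clear if $t=1$. For $t\ge2$ suppose not, and let $i$ and $j$ be the numbers of edges with no end and with exactly one end in $N$. Then $i+j\le3t+4$ and $2i+j\ge6t$, so $j\le8$. But $j\ge6t-2i$, which is at least $10$ if $t=2$ and at least $12$ if $t\ge3$.

Let $L$ be the envelope of $w$. For generic $\xi$, the space $M_\xi[N]$ is nonzero and lies in a pin space whose ratio $\alpha:\beta$ is a rational function of $\xi$. These spaces span $L[N]$. Lemma~\ref{lem:two} applies to $L$, whether $w$ is regular or singular. So the ratio takes at most two values, and it is therefore constant. Thus $0\ne L[N]\subseteq\Pi$ for one pin space $\Pi$.

By induction $w$ is singular and $M(H-w)[N]\not\subseteq\Pi$. By induction and Lemma~\ref{lem:close}, $L[N]\ne\Pi$. Hence $\dim L[N]=1$ and $\dim M(H-w)[N]=2$, contrary to Lemma~\ref{lem:tight}(b). \qed

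\subsection{Proof of (A)}

Call $(H,A)$ \emph{bad} if $H$ is an independent graph on $n$ vertices, $A$ is affine in $H$, and at most three vertices are linked to $A$. In that case $A$ is not rigid in $H$. We assume that a bad pair exists and derive a contradiction.

\subsubsection{Exchanging vertices of degree five}

\begin{lemma}\label{lem:bad}
Let $(H,A)$ be bad.
\begin{itemize}
\item[(i)] Every vertex of $A$ has degree at least four.
\item[(ii)] Every $w\notin A$ of degree at most five is singular. Its envelope $L$ consists of the motions of $H-w$ that are affine on $A$, and $\dim L[A]\ge2$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Suppose that $x\in A$ has degree at most three, and take $T=A-x$. Every $y\in M(H-x)$ extends to $H$. The extension is affine on $A$, so $Q_y(p_x)=0$. As $p_x$ is generic, $Q_y=0$ for all these $y$. Then $A$ is rigid, a contradiction.

(ii) The fields of $L$ are affine on $A$. Suppose that a graph $H'$ on $V-w$ has $M(H')\supseteq L$ and that $A$ is affine in $H'$. By induction four vertices are linked to $A$ in $H'$, and hence in $H$, which is impossible. So $w$ is singular and $A$ is not affine in $H-w$. Since $L$ is a hyperplane, it has the stated description, and $\dim M(H-w)[A]=\dim L[A]+1$. Now $L[A]\ne0$, and Lemma~\ref{lem:tight}(a) excludes $\dim L[A]=1$.
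\end{proof}

We make the situation symmetric by attaching a new vertex to $A$. Call $(G,U)$ \emph{admissible} if $G$ has $n+1$ vertices, $U$ is a set of pairwise nonadjacent vertices of degree at most five, and $(G-u,N(u))$ is bad for some $u\in U$. Admissible pairs exist by our assumption.

\begin{lemma}\label{lem:sym}
Let $(G,U)$ be admissible. Then $(G-u,N(u))$ is bad for every $u\in U$.
\end{lemma}
\begin{proof}
Let $(G-u,A)$ be bad, where $A=N(u)$, and let $w\in U-u$. By Lemma~\ref{lem:bad}, $w$ is singular in $G-u$. Let $L$ be its envelope.

Consider the conditions (\ref{eq:ext}) for attaching $u$ to $G-u-w$ at a generic position $\xi$. The kernel of $y\mapsto y(\lambda_A)$ is the hyperplane $L$, so the condition $y(\lambda_A)\cdot\xi=0$ defines $L$. The other condition, $Q_y(\xi)=0$, defines a hyperplane of $L$, and this varies with $\xi$ because $\dim L[A]\ge2$. Hence $G-w$ is independent, and $u$ has envelope $L$ in $G-w$. In particular $u$ is singular in $G-w$, and $N(w)$ is affine in $G-w$.

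If $N(w)=A$, the claim follows by symmetry. Otherwise $u$ is not linked to $N(w)$ in $G-w$, by Lemma~\ref{lem:sing}(iii). At most three other vertices are, by Lemma~\ref{lem:quadric} and $\dim L[N(w)]\ge2$.
\end{proof}

Thus all vertices of $U$ have degree five. By Lemmas~\ref{lem:sing} and~\ref{lem:bad}, any two distinct $u,u'\in U$ have the following property.
\begin{itemize}
\item[$(*)$] The vertex $u'$ is singular in $G-u$. A motion of $G-u-u'$ is affine on $N(u)$ if and only if it is affine on $N(u')$. These motions form a hyperplane $L$, and both $L[N(u)]$ and $L[N(u')]$ have dimension at least two.
\end{itemize}

Put $H_0=G-U$ and ${\cal A}=\{N(u):u\in U\}$. For $A\in{\cal A}$, let $U_A=\{u\in U:N(u)=A\}$, and let $B_A$ be the set of vertices linked to $A$ in $H_0$.

If two vertices of $H_0$ are linked in $G-u$, then by Lemma~\ref{lem:sing}(ii) they are linked in $G-u-u'$ for each $u'\in U-u$. Since $G-u$ is independent, they are linked in $H_0$. Together with Lemma~\ref{lem:sing}(iii), this shows that for all $u\in U$ and $A\in{\cal A}$,
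\begin{equation}\label{eq:linked}
\text{the set of vertices linked to $A$ in $G-u$ is }B_A\cup(U_A-u).
\end{equation}
In particular $|U_A|+|B_A|\le4$. We call $A$ \emph{full} if equality holds.

From now on $(G,U)$ is an admissible pair with $|U|$ maximum and, subject to this, $\sum_A|U_A|^2$ maximum. Degrees refer to $G$ unless stated otherwise.

\begin{lemma}\label{lem:extremal}
Every vertex of $H_0$ has degree at least five, and at least six if it lies in no member of ${\cal A}$. At most one member of ${\cal A}$ is not full.
\end{lemma}
\begin{proof}
The first statement follows from Lemma~\ref{lem:bad}(i) and the maximality of $|U|$. Suppose that $A\ne A'$ are not full, with $|U_A|\ge|U_{A'}|$, and take $u'\in U_{A'}$. By $(*)$ and (\ref{eq:linked}), the pair $(G-u',A)$ is bad. So we may attach $u'$ to $A$ instead of $A'$ and remain admissible. This increases $\sum|U_A|^2$.
\end{proof}

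\subsubsection{Degrees at full sets}

\begin{lemma}\label{lem:six}
If $A$ is full and $x\in A$ has degree at most six, then $x$ is adjacent to every vertex of $U$.
\end{lemma}
\begin{proof}
Suppose that $u'\in U$ is not adjacent to $x$. Take $u\in U_A$, put $H=G-u-u'$, and let $L\subset M(H)$ be the hyperplane in $(*)$. The three vertices of $B=B_A\cup(U_A-u)$ are linked to $A$ in $H$. By Lemma~\ref{lem:quadric}, $A\cap B=\emptyset$, and the forms $Q_y$ $(y\in L)$ are all the quadratic forms that vanish at the eight points of $A\cup B$. We are free to choose the generic configuration. We take these eight points close to general points of a sphere, so that some $Q_y$ with $y\in L$ has signature $(3,1)$.

\smallskip\noindent\emph{Step 1: eliminating $x$.}
Put $T=A-x$, $J=\cl(H)-x$ and $\mathbb F=\Q(p|_{V(J)})$. The vertex $x$ has degree at most five in $H$. So there is a set $Z$, disjoint from $B$ and with $|Z|\le2$, such that $J$ and the edges from $x$ to $B\cup Z$ span $\cl(H)$. Restriction identifies $M(H)$ with a subspace of $M(J)$ of codimension at most $|Z|$. Let
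\[
\widetilde L=\{y\in M(J):y\text{ is affine on }N(u')\}.
\]
This space is defined over $\mathbb F$, and $L=\widetilde L\cap M(H)$. For $y\in M(J)$, the form $Q_y$ vanishes at the seven points of $T\cup B$. Moreover $y$ extends to a motion of $H$ that is affine on $A$ if and only if the functionals
\begin{equation}\label{eq:func}
Q_y(\xi),\qquad \phi_z(y)\cdot\xi\quad(z\in Z)
\end{equation}
vanish at $\xi=p_x$. Indeed, the extension must be $y_x=m_yp_x$. So at $\xi=p_x$ these $|Z|+1$ functionals define $L$ in $M(J)$. But $L$ has codimension at most $|Z|$ in $\widetilde L$. Hence they are dependent on $\widetilde L$ for $\xi=p_x$, and therefore for every $\xi$.

\smallskip\noindent\emph{Step 2: $Z=\{z_1,z_2\}$, and $\phi_{z_1}=\tau\phi_{z_2}$ on $\widetilde L$ for some $\tau\ne0$.}
Suppose that the functionals $\phi_z(y)\cdot p_x$ $(z\in Z)$ are independent on $\widetilde L$. Then for $\xi$ near $p_x$, the functional $Q_y(\xi)$ is a combination of the functionals $\phi_z(y)\cdot\xi$. So for each $y\in L$ the form $Q_y$ vanishes near $p_x$ on the subspace $\{\xi:\phi_z(y)\cdot\xi=0\text{ for }z\in Z\}$, and hence on all of it. This subspace has dimension at least two, which is impossible for signature $(3,1)$.

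The functionals $\phi_z(y)\cdot\xi$ are therefore dependent on $\widetilde L$ for $\xi=p_x$, and so for every $\xi$. No $\phi_z$ with $z\in Z$ vanishes on $L$, as otherwise Lemma~\ref{lem:quadric}, applied to $B+z$, would give $\dim L[A]\le1$. Hence $Z=\{z_1,z_2\}$, and Lemma~\ref{lem:forms} applies to the pairs $(\phi_{z_1}(y),\phi_{z_2}(y))$ with $y\in\widetilde L$. If these formed a space of dimension at most one, they would vanish for $y\in L$, because $p_x$ is orthogonal to no nonzero vector over $\mathbb F$. This proves the claim. Write $\pi_y=\phi_{z_2}(y)$.

\smallskip\noindent\emph{Step 3: if $Y\subseteq\widetilde L$ is a subspace defined over $\mathbb F$ and $Q_y\ne0$ for some $y\in Y\cap L$, then $Q_y(p_x)$ and $\pi_y\cdot p_x$ are independent on $Y$.}
Otherwise apply Lemma~\ref{lem:forms} to the pairs $(Q_y,\pi_y)$ with $y\in Y$. If they form a space of dimension at most one, then $Q_y(p_x)=0$ forces $Q_y=0$, since $p_x$ is generic. If $\pi_y=0$ throughout, then $Q_y=0$ on $Y\cap L$, by Lemma~\ref{lem:quadric} applied to $B\cup Z$. In the remaining case each $Q_y$ is a product of two linear forms. It is then zero, because seven generic points do not lie on two planes. Each case contradicts the hypothesis.

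\smallskip\noindent\emph{Step 4: replacing $u'$ by two edges.}
By Step 3, $L$ has codimension two in $\widetilde L$. It follows that $M(H)$ has codimension exactly two in $M(J)$. So $L$ has codimension three in $M(J)$, and $\widetilde L$ is a hyperplane of $M(J)$. As the functionals (\ref{eq:func}) define $L$, the identity $\phi_{z_1}=\tau\phi_{z_2}$ cannot hold on all of $M(J)$. Thus for some $t\in T$ the equation $\eps_y(z_1,t)=\tau\eps_y(z_2,t)$ defines $\widetilde L$ in $M(J)$. Put
\[
J'=J+z_1t+z_2t,\qquad H'=H+z_1t+z_2t .
\]
Then $M(J')=\{y\in\widetilde L:\pi_y\cdot p_t=0\}$, and $M(H')$ is a subspace of codimension at most one in $L$. So $A$ is affine and not rigid in $H'$, a graph with $n-1$ vertices. By induction some $z\notin B$ is linked to $A$ in $H'$. By Lemma~\ref{lem:quadric}, $z\notin A$.

\smallskip\noindent\emph{Step 5: a hidden pin.}
The space $Y=\{y\in M(J'):\phi_z(y)=0\}$ contains $M(H')$, so Step 3 applies to it. On the space of pairs $(Q_y,\pi_y)$ with $y\in Y$, the two evaluations at $p_x$ are independent and have a nonzero common kernel. This space therefore has dimension at least three. The forms $Q_y$ vanish at the eight points of $T\cup B\cup\{z\}$, so they span at most two dimensions. Hence some $y\in M(J')$ has $Q_y=0$ and $\pi_y\ne0$.

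The motions of $J'+K(T)$ are the $y\in M(J')$ with $Q_y=0$. After subtracting a trivial field, each of them satisfies
\[
y|_T=0,\qquad y_{z_1}=\tau\pi_y,\qquad y_{z_2}=\pi_y .
\]
Since $\pi_y\ne0$ occurs, $z_1,z_2\notin T$. Choose $c_1,c_2,c_3\in T$ such that $p_{z_1}-\tau p_{z_2}$ is not in the span of the $p_{c_i}$. The dependency $\lambda$ of $\{z_1,z_2,c_1,c_2,c_3\}$ then has $\tau\lambda_{z_1}+\lambda_{z_2}\ne0$. So $J'+K(T)$ has a hidden pin, contrary to (P).
\end{proof}

\begin{lemma}\label{lem:eight}
Suppose that $|U|\ge7$. Let $A,A'\in{\cal A}$ be distinct intersecting sets with $|U_A|=|U_{A'}|=3$ and $B_A=B_{A'}=\{b\}$. Then $b$ has degree at least eight.
\end{lemma}
\begin{proof}
Put $S=A\cup A'$. Then $|S|\le9$, and $b\notin S$ by $(*)$ and Lemma~\ref{lem:quadric}. Choose $u\in U\setminus(U_A\cup U_{A'})$. Since $G-u$ is independent, the six vertices of $U_A\cup U_{A'}$ impose twelve independent conditions (\ref{eq:ext}) on $M(H_0)[S]$. By $(*)$, $A$ is not rigid in $G-u$, so these conditions have a nonzero solution. Hence $\dim M(H_0)[S]\ge13$.

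The star joining $b$ to $S$ lies in $\cl(H_0)$, and its motion space has dimension $2|S|-3$ modulo trivial fields. So $|S|\ge8$, and it suffices to show that this star is independent over $H_0-b$.

If it is not, some stress of $\cl(H_0)$ has a nonzero $b$-th row $\delta$ supported on $S+b$. By Lemma~\ref{lem:stress}, $y(\delta)=0$ for every $y\in M(H_0)$. On the motions of the star, the map $y\mapsto y(\delta)$ has rank at least three. Indeed, $\delta$ has at least four nonzero entries in $S$, and we may take $y_b=0$ and arbitrary $y_v\perp p_v,p_b$ for $v\in S$. Hence $\dim M(H_0)[S]\le2|S|-6\le12$, a contradiction.
\end{proof}

\subsubsection{Counting degrees}

Give each vertex $v$ of $G$ the charge $\deg v-6$. For $u\in U$, the graph $G-u$ is independent and not rigid. So $|E(G)|\le(3n-7)+5$, and
\begin{equation}\label{eq:charge}
\text{the total charge is }2|E(G)|-6(n+1)\le-10 .
\end{equation}
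By Lemma~\ref{lem:extremal} we can choose $A^*\in{\cal A}$ such that all other members of ${\cal A}$ are full. Each vertex of $U$ has charge $-1$, and each vertex of $A^*$ has charge at least $-1$. By Lemmas~\ref{lem:extremal} and~\ref{lem:six}, every other vertex has nonnegative charge, and positive charge if it lies in a member of ${\cal A}$.

We first bound $|U|$ from below. If ${\cal A}=\{A^*\}$, the total charge is at least $-4-5$, contrary to (\ref{eq:charge}). So there is a full set $A\ne A^*$. The total charge is then at least $-|U|-5+1$, which gives $|U|\ge6$. By Lemma~\ref{lem:six}, the vertices of $A\cap A^*$ therefore have nonnegative charge. Since $|A\setminus A^*|=|A^*\setminus A|$, the total charge is at least $-|U|$. Thus $|U|\ge10$.

By Lemma~\ref{lem:six} again, every vertex of a full set has degree at least seven. Also $B_A\cap A=\emptyset$ for every full $A$, by $(*)$ and Lemma~\ref{lem:quadric}. Let $U'$ be the union of the sets $U_A$ with $A$ full, so that $|U\setminus U'|\le3$.

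Call a vertex \emph{exceptional} if it has degree seven and at least six neighbors in $U'$. An exceptional vertex $x$ has degree at most one in $H_0$, so in $H_0$ it is linked only to itself and to its neighbor, if any. Every full set $A$ containing $x$ thus has $|B_A|\le1$ and $3\le|U_A|\le4$. It follows that $x$ lies in exactly two full sets $A,A'$, and that $B_A$ and $B_{A'}$ are not both empty. Hence $x$ has a neighbor $b$ in $H_0$, $|U_A|=|U_{A'}|=3$, and $B_A=B_{A'}=\{b\}$. By Lemma~\ref{lem:eight}, $b$ has degree at least eight.

Now redistribute the charge by two rules.
\begin{itemize}
\item Every vertex sends $1/5$ to each of its neighbors in $U'$.
\item Every vertex of degree at least eight sends $1/5$ to each exceptional neighbor.
\end{itemize}
A vertex of degree $j\ge8$ keeps at least $j-6-j/5>0$. A vertex of degree seven that is not exceptional sends at most $1$. An exceptional vertex sends $6/5$ and receives $1/5$. Each vertex of $U'$ ends with charge $0$. No other charge changes.

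So only vertices of $(U\setminus U')\cup A^*$ can end with negative charge, and each of them has charge at least $-1$. The total is at least $-8$, contrary to (\ref{eq:charge}). This proves (A), and completes the proofs of Theorems~\ref{thm:strong} and~\ref{thm:main}. \qed

\section{Bodies of Arbitrary Dimension}\label{sec:mixed}

Theorems~\ref{thm:main} and~\ref{thm:CJT} give the characterization for bar-joint frameworks.

\begin{corollary}\label{cor:rank}
For $E\subseteq E(K_n)$,
\[
r(E)=\min\{|E\cup C_1\cup\dots\cup C_t|-t\},
\]
where the minimum is over all proper sequences of copies of $K_5$ in $K_n$. A graph on $n\ge3$ vertices is generically rigid in $\R^3$ if and only if this minimum is $3n-6$. Moreover, Dress's formula holds for every closed graph.
\end{corollary}

We now return to the model of~\cite{Tan}. Let $G=(V,E)$ be a loopless multigraph. Each $v\in V$ represents a rigid flat in $\R^3$ of dimension $k_v\in\{0,1,2,3\}$, that is, a joint, a rod, a panel or a body. Each edge represents a bar between two of these flats. The flats, and the ends of the bars on them, are generic.

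Choose disjoint sets $S_v$ with $|S_v|=k_v+1$, and put $I=\bigcup_vK(S_v)$. For $F\subseteq E$, let $\widetilde F$ consist of $I$ and of all edges between $S_u$ and $S_v$ for $uv\in F$.

\begin{theorem}\label{thm:mixed}
The bars of $E$ impose independent constraints if and only if
\begin{equation}\label{eq:mixed}
|F|\le|\widetilde F\cup C_1\cup\dots\cup C_t|-t-|I|
\end{equation}
for every $F\subseteq E$ and every proper sequence $C_1,\dots,C_t$ of copies of $K_5$ on $\bigcup_vS_v$.
\end{theorem}
\begin{proof}
Span the flat of $v$ by generic points indexed by $S_v$. The infinitesimal motions of the unlinked flats form the space $M(I)$. A bar $e=uv$ with ends $p(\mu)$ and $p(\nu)$, where $\mu\in\R^{S_u}$ and $\nu\in\R^{S_v}$, gives the functional $x_e:y\mapsto\eps_y(\mu,\nu)$ on $M(I)$. As $\mu$ and $\nu$ vary, these functionals span the same space $A_e$ as the edges between $S_u$ and $S_v$. So $\dim\sum_{e\in F}A_e=r(\widetilde F)-|I|$.

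Since the ends are generic, a span of other bars that contains $x_e$ contains $A_e$. Under this hypothesis Lov\'asz's theorem on flats (\cite{Lov}; see also \cite[Theorem 2.1]{Tan}) says that the $x_e$ are independent if and only if $|F|\le\dim\sum_{e\in F}A_e$ for all $F\subseteq E$. Now apply Corollary~\ref{cor:rank}.
\end{proof}

\noindent\emph{Remark.} If there are only bodies and rods, we recover (\ref{eq:tan}). Its necessity is the usual count of degrees of freedom. For sufficiency, note that $\widetilde F$ is invariant under permutations of each $S_v$. So every maximal clique $X$ of $\cl(\widetilde F)$ is a union of sets $S_v$, and every edge outside $I$ lies in exactly one such clique. Let $X$ consist of $b_X$ bodies and $r_X$ rods. Dress's formula gives
\[
r(\widetilde F)-|I|=\sum_X(6b_X+5r_X-6),
\]
where the sum is over the maximal cliques with $b_X+r_X\ge2$. Applying (\ref{eq:tan}) to the bars of $F$ inside each clique yields (\ref{eq:mixed}).

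\medskip
Other results known for ${\cal C}$ also pass to ${\cal R}_3$. It is the unique maximal abstract $3$-rigidity matroid~\cite{CJT1}, as Graver conjectured. The X-replacement and double V-replacement operations of Tay and Whiteley~\cite{TW} preserve independence~\cite{W96,CJT1}. The conjectured rank formula for body-pin graphs holds~\cite{JJV}. Finally, generic rigidity in $\R^3$ belongs to $\mathrm{NP}\cap\text{co-NP}$~\cite{CJT2}.

Our results concern $\R^3$ only. In dimensions $d\ge4$ the rigidity and cofactor matroids differ~\cite{W96}. The characterization also leaves the algorithmic question open.

\begin{problem}
Can the rank in Corollary~\ref{cor:rank} be computed in deterministic polynomial time?
\end{problem}

\end{document}
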